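\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,geometry,amssymb,amsthm,amsmath,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\title{Genealogy and speed of $N$-branching random walks\\ beyond the solvable case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a population of $N$ individuals on the real line. Each individual has finitely many children, displaced according to a general point process with exponential moments and non-singular intensity. The next generation is sampled without replacement with weights $\e^{\beta x}$; for $\beta=\infty$ this is the $N$-branching random walk. For every $\beta\in(0,\infty]$ and every initial condition, we prove that the genealogy converges to the Bolthausen-Sznitman coalescent on the time scale $(\log N)^3$, and we obtain the $3\log\log N$ correction to the speed. Both results were predicted by Brunet, Derrida, Mueller and Munier.
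\end{abstract}

\section{Introduction}

A \emph{branching-selection particle system} alternates between reproduction, in which individuals are replaced by randomly displaced children, and selection, in which only $N$ children are kept. The position of an individual represents its fitness. The basic example is the $N$-branching random walk \cite{BD97}, in which the $N$ rightmost children are kept.

Brunet, Derrida, Mueller and Munier \cite{BDMM06,BDMM07} made two predictions for such systems. For a generic light-tailed reproduction law, the speed should fall short of its limit by a multiple of $(\log N+3\log\log N)^{-2}$. The genealogy should converge, on the time scale $(\log N)^3$, to the Bolthausen-Sznitman coalescent.

B\'erard and Gou\'er\'e \cite{BeG10} proved the leading correction $(\log N)^{-2}$ to the speed; see also \cite{Mal15} and, for the noisy F-KPP equation, \cite{MMQ11}. Berestycki, Berestycki and Schweinsberg \cite{BBS13} obtained the predicted genealogy for branching Brownian motion absorbed at a line, where families evolve independently and the population size is not fixed. Maillard \cite{Mai16} found the displacement of the $N$-branching Brownian motion over times of order $(\log N)^3$, including the term $3\log\log N$, for a particular initial law. As he explains, his couplings do not preserve the genealogy, and his result does not determine the long-time speed.

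For branching random walks with exactly $N$ particles, the Bolthausen-Sznitman limit is known in solvable models, where children form a Poisson process with intensity $\e^{-x}\d x$. Cortines and Mallein \cite{CM17} proved it when children are sampled with weights $\e^{\beta x}$, $\beta\in(1,\infty]$. Schertzer and Wences \cite{SW23} added a truncation step and found a phase transition for $\beta<1$. In these models the generations are independent up to translation and the time scale is $\log N$. For the same sampling rule with general displacements and a number of children growing like a power of $N$, the evolution of the profile is studied in \cite{DST25}, where the genealogy is left as a conjecture. Heavy-tailed displacements lead to a different coalescent \cite{PRT22}.

In this article we remove the solvability assumption from \cite{CM17}. Let $\cL$ be a point process on $\R$ with $1\le\#\cL<\infty$ a.s., and set $\kappa(\theta)=\log\E\sum_{\ell\in\cL}\e^{\theta\ell}$. We assume:
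\begin{enumerate}[(H1)]
\item there are $\theta_*,\eta>0$ such that $\E\big[(\sum_{\ell\in\cL}\e^{\theta\ell})^2\big]<\infty$ for $\theta\in[-\eta,\theta_*+\eta]$, and $\theta_*\kappa'(\theta_*)=\kappa(\theta_*)$;
\item the intensity measure of $\cL$ has a non-zero absolutely continuous part.
\end{enumerate}
Then $\kappa$ is strictly convex and $\E\#\cL>1$. Two children with independent Gaussian or uniform displacements are examples. We write $v_*=\kappa'(\theta_*)$ and $\sigma^2=\theta_*^2\kappa''(\theta_*)$.

Given $\beta\in(0,\infty]$, the \emph{$(N,\beta)$-branching random walk} $(X_t^N(i),\,i\le N)$ evolves as follows.
\begin{enumerate}[i.]
\item Each individual is replaced by children, displaced from it by an independent copy of $\cL$.
\item We sample $N$ children successively without replacement, a child at $x$ having weight $\e^{\beta x}$. If $\beta=\infty$ we keep the $N$ rightmost children, breaking ties at random.
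\end{enumerate}
Our first result gives the speed.

\begin{theorem}\label{thm:speed}
Assume \textup{(H1)} and \textup{(H2)}, and let $\beta\in(0,\infty]$. There is $C$ such that, for $N$ large and any initial configuration, almost surely every limit point of $t^{-1}\max_iX^N_t(i)$ as $t\to\infty$ has the form
\[
v_*-\frac{\pi^2\sigma^2}{2\theta_*\,(\log N+3\log\log N+r)^2},\qquad |r|\le C\log\log\log N .
\]
\end{theorem}

Sample $n$ individuals uniformly from generation $t_N$, and let $\Pi^N_n(t)$ be the partition of $\{1,\dots,n\}$ that groups those with the same ancestor in generation $t_N-t$. In the Bolthausen-Sznitman coalescent, any given $j$ of $b$ blocks merge at rate $\int_0^1x^{j-2}(1-x)^{b-j}\d x$. The main result is the following.

\begin{theorem}\label{thm:coal}
Assume \textup{(H1)} and \textup{(H2)}, let $\beta\in(0,\infty]$, and set
\[
\tau_N=\frac{(\log N)^3}{\pi^2\sigma^2}.
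\]
If $t_N/\tau_N\to\infty$, then for every $n$ and any sequence of initial configurations, the finite-dimensional distributions of $(\Pi^N_n(\lfloor t\tau_N\rfloor),\,t\ge0)$ converge to those of the Bolthausen-Sznitman coalescent on $\{1,\dots,n\}$.
\end{theorem}

Neither the time scale nor the limit depends on $\beta$. Convergence in the Skorokhod $J_1$ topology is false in general, since with two children per individual three lineages never merge in a single generation. The Poisson law of \cite{CM17} has $\kappa\equiv\infty$ and a different time scale, so it is not a special case. We do not treat lattice displacements or continuous time.

The proof does not analyze the rare excursions to the right that cause the mergers. We use the probability of surviving above a line to build a position $H$ of the cloud which, without selection, is almost a martingale plus a linear drift. Any further drift is due to the rejected children. We show that their ancestry is well mixed, and this lets us compute the drift of $H$ when different families are translated by different amounts. The result is the generator of the Bolthausen-Sznitman frequency process.

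Several ingredients come from earlier work. Product martingales go back to McKean and Neveu \cite{Nev88}, and $H$ plays the role of the equivalent position of \cite{BDMM07,CM17}. The estimate of the survival probability refines the method of sub- and supersolutions of \cite{BeG11}. The sine-weighted mass is the one of \cite{BBS13}. Reading the motion of a front from what is removed at its boundary is in the spirit of \cite{BBD18}.

\paragraph*{Notation.} We set $L=\log N$ and
\[
k=\lceil(\log L)^2\rceil,\quad K=k^3,\quad D=K^4,\quad \Lambda=L+D,\quad T=\lceil kL^2\rceil,\quad s=\lfloor L^2/D^2\rfloor .
\]
Thus $k^2=o(K)$, and any power of $D$ is smaller than any positive power of $L$. Throughout, $N$ is large. The constants $c,C>0$ may change from line to line and never depend on $N$ or on the initial configuration. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $O(L^{-c})$. It holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(L^{-p})$ for every $p$. We freely intersect polynomially many (in $L$) events of the second kind.

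\subsection*{Preliminary results}

Replacing $\ell$ by $\theta_*(\ell-v_*)$ and $\beta$ by $\beta/\theta_*$, we assume that $\theta_*=1$ and $v_*=0$. Then $\kappa(1)=\kappa'(1)=0$ and $\kappa''(1)=\sigma^2$.

We construct the process inside a branching random walk without selection. Give each individual an independent copy of the \emph{noise} $G=-\beta^{-1}\log\mathbf e$, where $\mathbf e$ is standard exponential ($G=0$ if $\beta=\infty$). The \emph{score} of an individual is its position plus its noise. By the usual argument with exponential clocks, also used in \cite{DST25}, selection keeps the $N$ children with the highest scores. The \emph{threshold} $b_t$ is the $N$th highest score in generation $t\ge1$. Ties are broken by independent uniform marks; scores are then formally pairs in lexicographic order, which changes nothing below.

Let $\xi'_t$ and $\xi_t$ be the configurations in generation $t$ before and after selection, and let $(\cF_t)$ be the filtration. We set
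\[
\mu_t=\sum_{x\in\xi_t}\e^x\delta_x,\qquad \nu_t=\sum_{x\in\xi'_t\setminus\xi_t}\e^x\delta_x,\qquad M_t=\mu_t(\R),
\]
and call $\e^x$ the \emph{mass} of an individual at $x$. The process $(M_t)$ is a supermartingale.

Under $\P_x$, let $S$ be a random walk started at $x$ whose step law is $f\mapsto\E\sum_{\ell\in\cL}\e^\ell f(\ell)$, and let $(G_j)$ be independent noises. The steps are centered, with variance $\sigma^2$ and exponential moments. The many-to-one formula states that, without selection, the expected mass of the descendants of $x$ whose lineage has a given property is $\e^x$ times the $\P_x$-probability that $(S_j,G_j)$ has this property. When the walk starts in generation $t$, we write
\[
\zeta=\min\{j\ge1:S_j+G_j<b_{t+j}\}.
\]
Under $\P_x$ the thresholds are always \emph{frozen} at their realized values.

We use two classical facts. By (H2), the law of $S_2-S_0$ dominates a multiple of a uniform law. A sum of $n$ independent uniform variables has a unimodal density of order at most $n^{-1/2}$, so
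\begin{equation}\label{eq:tv}
\|\P_x(S_n\in\cdot)-\P_y(S_n\in\cdot)\|_{\mathrm{TV}}\le C(1+|x-y|)\,n^{-1/2}.
\end{equation}
Next, the Koml\'os-Major-Tusn\'ady theorem \cite{KMT76} couples $S$ with a Brownian motion $B$ of variance $\sigma^2$ so that $\P(\max_{j\le n}|S_j-B_j|>C\log n+y)\le C\e^{-cy}$. Hence, outside an event of probability $\e^{-cK}$, we have $|G_j|\le K/4$ and $|S_j-B_u|\le K/4$ for all $j\le L^3$ and $|u-j|\le1$. If the thresholds lie in $[-K/4,K/4]$, then outside this event
\begin{equation}\label{eq:kmt}
\{\textstyle\min_{[0,r]}B>K\}\subset\{\zeta>r\}\subset\{\min_{[0,r]}B>-K\},\qquad 1\le r\le L^3 .
\end{equation}
The density of $B_r$ killed at $0$ is at most $Cy/r$ at the point $y$, whatever the starting point. Therefore, for such thresholds,
\begin{equation}\label{eq:ballot}
\sup_x\P_x(\zeta>r,\ S_r\le y)\le Cy^2/r,\qquad y\ge K,\quad 1\le r\le L^3 .
\end{equation}

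\paragraph*{Organization of the paper.} Section~\ref{sec:q} constructs $H$. Section~\ref{sec:apriori} contains a law of large numbers and a priori bounds on the threshold. Section~\ref{sec:relax} shows that all families relax to the same profile. In Section~\ref{sec:proofs} we compute the effect of selection on $H$ and prove both theorems.

\section{The survival probability and the position of the cloud}\label{sec:q}

Near $z=1$ we have $\kappa(z)/z=\frac{\sigma^2}2\chi(z-1)^2$, where $\chi$ is analytic, real on the real axis, and $\chi(u)=u+O(u^2)$. Taking $\chi(z-1)$ purely imaginary, we find real numbers $\theta=1+O(\Lambda^{-2})$ and
\begin{equation}\label{eq:v}
v=-\frac{\pi^2\sigma^2}{2\Lambda^2}+O(\Lambda^{-4})
\end{equation}
such that $\kappa(z)=vz$ at $z=\theta+i\pi/\Lambda$.

Let $q(x)$ be the probability that the branching random walk without selection, started at $x$, has an infinite lineage lying in $[vt,\infty)$ at every time $t\ge0$. The function $q$ is nondecreasing and vanishes on $(-\infty,0)$. On $[0,\infty)$ it solves $q=\cT q$, where
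\[
\cT q(x)=1-\E\prod_{\ell\in\cL}\big(1-q(x+\ell-v)\big).
\]
It is the limit of the probabilities of survival up to time $n$. So it dominates every $[0,1]$-valued function $q_0\le\cT q_0$ that vanishes on $(-\infty,0)$. We write $g(x)=\e^{\Lambda-x}q(x)$.

\begin{lemma}\label{lem:q}
\begin{enumerate}[(a)]
\item On $[0,\Lambda]$ we have $g(x)\asymp1+\min(x,\Lambda-x)$. On $\R$ we have $1-q(x)\le C\e^{-c(x-\Lambda)}$.
\item There is $A=A_N\asymp1$ such that $g(x)=\frac{A\Lambda}{\pi}\sin(\pi x/\Lambda)\1_{[0,\Lambda]}(x)+O(K^2)$ on $\R$.
\item There is $d_N=O(\log D)$ such that $g(x)=A(x+d_N)+o(1)$, uniformly for $|x-D|\le3K$.
\end{enumerate}
\end{lemma}

In particular, $q(x)\le CL\e^{x-\Lambda}$ and $q(x)\le C\e^{2(x-\Lambda)/3}$ for all $x$.

\begin{proof}
Let $\cP f(x)=\e^{-v}\E_0f(x+S_1-v)$. If $q_0=\e^{x-\Lambda}f$ is $[0,1]$-valued and $q_0(x)\le\epsilon\,\e^{2(x-\Lambda)/3}$ for all $x$, the Bonferroni inequalities and (H1) give
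\begin{equation}\label{eq:bonf}
0\le\cP f(x)-\e^{\Lambda-x}\cT q_0(x)\le C\epsilon^2\e^{(x-\Lambda)/3}.
\end{equation}
The first inequality does not need the bound on $q_0$. The function
\[
\varsigma(x)=\tfrac\Lambda\pi\,\e^{(\theta-1)x}\sin(\pi x/\Lambda)\1_{[-\Lambda,2\Lambda]}(x)
\]
is $2$-Lipschitz, and $\cP\varsigma=\varsigma+O(\e^{-c\Lambda})$ on $[-\Lambda/2,3\Lambda/2]$ by the choice of $\theta$ and $v$. Fix $\gamma\in(0,1/3)$ so small that this error is $o(\e^{-2\gamma\Lambda})$ and $\E_0\e^{3\gamma|S_1|}<\infty$. By strict convexity, $\cP\e^{\pm\gamma x}\ge(1+c)\e^{\pm\gamma x}$. Below, $R$ is a large constant.

\emph{Upper bound.} Let $J=[0,\Lambda-2R]$ and $\phi(x)=\varsigma(x+R)-\e^{-\gamma x}-\e^{\gamma(x-\Lambda+2R)}$. On $J$ we have $\cP\phi\le\phi-c\e^{-\gamma\delta}$, where $\delta(x)$ is the distance from $x$ to the endpoints of $J$. The function $(1-\phi)_+$ is at most $C\e^{\gamma\operatorname{dist}(x,J)}$. It vanishes within a distance $R'$ of $J$, where $R'\to\infty$ as $R\to\infty$. Hence $\cP(1-\phi)_+\le C\e^{-2\gamma(\delta+R')}$ on $J$. For large $R$, the function $\bar g=\max(\phi,1)$ thus satisfies $\sup_J\cP\bar g/\bar g<1$. Since $g\le\cP g$ on $J$ and $g\le\e^{2R}$ off $J$, considering $\sup g/\bar g$ gives $g\le\e^{2R}\bar g$.

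\emph{Lower bound.} Now let $\phi(x)=\varsigma(x-1)+\e^{\gamma(x-\Lambda-R)}$. It is negative on $[-\Lambda/2,0]$ and on $[\Lambda+3,\Lambda+R]$, and $\phi_+\le\e^{\gamma(x-\Lambda-R)}$ to the left and to the right of $[-\Lambda/2,\Lambda+R]$. So $\underline g=\phi_+\1_{[0,\Lambda+3]}$ satisfies, on $[0,\Lambda+3]$,
\[
\cP\underline g\ge\phi+c\e^{\gamma(x-\Lambda-R)}-C\e^{2\gamma(x-\Lambda-R)}-o(\e^{-\gamma\Lambda})\ge\phi+c'\e^{\gamma(x-\Lambda)}
\]
for large $R$. By \eqref{eq:bonf}, $q_0=\epsilon\,\e^{x-\Lambda}\underline g$ satisfies $q_0\le\cT q_0$ if $\epsilon$ is a small constant. This gives the lower bound on $[2,\Lambda]$. A bounded number of upward steps extends it to $[0,2]$.

\emph{Tail.} Let $\ell_1=\max\cL$. Let $Y=1-q(\Lambda)\le1-c$ if $\cL$ has two points above $-R$, and $Y=1$ otherwise. For $x\ge\Lambda+R$ we have $1-q(x)\le\E[Y(1-q(x+\ell_1))]$. Choose $R$ so that $\E Y\le1-c$, and then $\gamma'>0$ so that $\E[Y\e^{-\gamma'\ell_1}]\le1$. Iterating until the walk with steps $\ell_1$ falls below $\Lambda+R$ gives $1-q(x)\le\e^{-\gamma'(x-\Lambda-R)}$. This proves (a).

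\emph{Proof of (b).} Put $A=g(\Lambda/2)/\varsigma(\Lambda/2)$ and $f=g-A\varsigma$. Then $|f|\le C\Lambda$ on $\R$, and by \eqref{eq:bonf} $|\cP f-f|\le C\e^{-K/3}$ on $[0,\Lambda-K]$. Suppose that $y\ge K$ and that $|f|\le\Theta$ on $[x-2y,x+2y]\subset[0,\Lambda-K]$. In $\lfloor y^2/K\rfloor$ steps the walk $\tilde S_j=S_j-vj$ moves by more than $y$ with probability at most $\e^{-cK}$. Iterating $\cP$ for that many steps and using \eqref{eq:tv}, we get
\begin{equation}\label{eq:smooth}
|f(x')-f(x)|\le C\Theta(1+|x-x'|)\sqrt K/y+o(1),\qquad|x'-x|\le y .
\end{equation}
Let $\vartheta$ be the exit time of $\tilde S$ from an interval $J\subset[0,\Lambda-K]$ of length at most $\Lambda/2$. The principal Dirichlet eigenvalue of $B$ on $J$ is at least $2\pi^2\sigma^2/\Lambda^2\sim4|v|$. So Donsker's theorem and the Markov property give $\E_x\e^{2|v|\vartheta}\le C$. Optional stopping and the Cauchy-Schwarz inequality yield
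\begin{equation}\label{eq:max}
|f(x)|\le C\big(\E_xf(\tilde S_\vartheta)^2\big)^{1/2}+o(1),\qquad x\in J .
\end{equation}
The overshoot exceeds $K$ with probability at most $\e^{-cK}$. We have $|f|\le CK$ on $[-K,0]$ and on $[\Lambda-K,\Lambda]$. By \eqref{eq:smooth} with $y=\Lambda/8$, we have $|f|\le CK^{3/2}$ within distance $K$ of $\Lambda/2$. Applying \eqref{eq:max} to $[0,\Lambda/2]$ and $[\Lambda/2,\Lambda-K]$ gives $|f|\le K^2$ on $[0,\Lambda]$, and (b) follows.

\emph{Proof of (c).} By \eqref{eq:smooth} with $x=D$, $y=D/4$ and $\Theta=K^2$, we have $f=f(D)+o(1)$ on $[D-3K,D+3K]$. Apply \eqref{eq:max} with $J=[0,D^2]$ and $x=D$. As $\E_D\vartheta\le CD^4$, the largest step up to time $\vartheta$ has second moment $O(\log^2D)$. By optional stopping, the walk exits at the top with probability $O(1/D)$. Thus $f(D)^2\le C(\log^2D+K^4/D)$. Since $\varsigma(x)=x+o(1)$ on $[0,2D]$, (c) holds with $d_N=f(D)/A$.
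\end{proof}

For a finite configuration $\xi$, define
\[
F(\xi,a)=\prod_{x\in\xi}\big(1-q(x-a)\big),\qquad H(\xi)=\int_\R\big(\1_{\{a>0\}}-F(\xi,a)\big)\d a .
\]
The function $H$ is increasing in each position and commutes with translations. By Lemma~\ref{lem:q}(a),
\begin{equation}\label{eq:Hmax}
\max\xi-CL\le H(\xi)\le\max\xi .
\end{equation}

We shall give the individuals of some generation \emph{types} in a fixed finite set $\cJ$. Types are inherited and play no role in the dynamics. For $\alpha\in[-1,1]^\cJ$, put $\lambda_j=\e^{\alpha_j}$ and let $\xi^\alpha$ be obtained from $\xi$ by translating each individual of type $j$ by $\alpha_j$. We write $F^\alpha_t(a)=F(\xi^\alpha_t,a)$ and $H^\alpha_t=H(\xi^\alpha_t)$, and we drop $\alpha$ when it is zero. Note that $|H^\alpha_t-H_t|\le1$. The \emph{loss} due to selection is
\begin{equation}\label{eq:loss}
\Delta^\alpha_t=H(\xi'^\alpha_t)-H(\xi^\alpha_t)=\int_\R F^\alpha_t(a)\Big(1-\prod_{x\in\xi'^\alpha_t\setminus\xi^\alpha_t}\big(1-q(x-a)\big)\Big)\d a .
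\end{equation}

\begin{lemma}\label{lem:mart}
For every configuration,
\begin{gather}
F_t(a)-CL\e^{-D}\le\E\big[F(\xi'_{t+1},a+v)\mid\cF_t\big]\le F_t(a),\label{eq:martF}\\
\E\big[H^\alpha_{t+1}+\Delta^\alpha_{t+1}\mid\cF_t\big]=H^\alpha_t+v+O(L^2\e^{-D}).\label{eq:martH}
\end{gather}
The conditional second moments of $\Delta^\alpha_{t+1}$ and $H^\alpha_{t+1}-H^\alpha_t$ are at most $CL^2$.
\end{lemma}

\begin{proof}
The conditional expectation in \eqref{eq:martF} equals $\prod_{x\in\xi_t}(1-\cT q(x-a))$. We have $\cT q=q$ on $[0,\infty)$, and $\cT q(x)\le CL\e^{x-\Lambda}$ on $(-\infty,0)$, where $q=0$. Since $N\e^{-\Lambda}=\e^{-D}$, this expectation is smaller than $F_t(a)$ by an amount between $0$ and
\[
CL\e^{-D}F_t(a)\min(1,\e^{\max\xi_t-a}).
\]
This gives \eqref{eq:martF}. Integrating in $a$ gives \eqref{eq:martH}, the argument being the same for $\xi^\alpha_t$. Finally, selection lowers the maximum by at most twice the largest absolute noise among the children. The moment bounds follow from this, \eqref{eq:Hmax} and (H1).
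\end{proof}

\section{A priori estimates}\label{sec:apriori}

\subsection{Linear evolution of the mass}

The thresholds depend on the whole population. The next lemma shows that they may nevertheless be treated as frozen. Fix a set $\mathcal S$ of individuals of generation $0$ and a level $U$. Let $\tilde\mu_r$ and $\tilde\nu_r$ be the parts of $\mu_r$ and $\nu_r$ due to lineages that start in $\mathcal S$ and stay in $(-\infty,U]$.

\begin{lemma}\label{lem:lln}
With the supremum taken over $1\le r\le n$ and all intervals $I$,
\[
\E\sup\Big|\tilde\mu_r(I)-\int\tilde\mu_0(\d x)\,\P_x\big(\zeta>r,\ \max_{j\le r}S_j\le U,\ S_r\in I\big)\Big|\le Cn\sqrt{L\e^UM_0}.
\]
The same holds for $\tilde\nu_r$, with $\zeta=r$ in place of $\zeta>r$.
\end{lemma}

\begin{proof}
For an interval $J\subset(-\infty,U]$ and a level $b$, consider the children of the individuals counted in $\tilde\mu_{j-1}$ that have position in $J$ and score at least $b$. Let $\epsilon_j$ be the supremum, over $J$ and $b$, of the absolute difference between their mass and its conditional mean given $\cF_{j-1}$. This mass is a sum of conditionally independent terms, one for each parent. If there are $n'$ children in all, at most $(n'+1)^3$ subsets of them arise as $J$ and $b$ vary. Let $W_i$ be the total mass of the children of parent $i$. Symmetrization and the maximal inequality for finitely many Rademacher sums give
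\[
\E\epsilon_j\le C\,\E\Big[\Big(\log(n'+2)\sum_iW_i^2\Big)^{1/2}\Big]\le C\sqrt{L\e^UM_0}.
\]
Here we used $\E n'\le CN$ and $\E[\sum_iW_i^2\mid\cF_{j-1}]\le C\e^UM_{j-1}$.

Let $\psi_j(x)$ be the probability that the walk, started from $x$ at time $j$, meets all the constraints in the statement at times $j+1,\dots,r$, with $\psi_r=\1_I$. For fixed steps and noises, the set of admissible $x$ is an interval. So $\psi_j$ is an average of indicators of intervals, whatever the thresholds are. It follows that $|\tilde\mu_j(\psi_j)-\tilde\mu_{j-1}(\psi_{j-1})|\le\epsilon_j$, and we sum over $j$. For $\tilde\nu_r$, subtract this estimate from the one in which $b_r$ is replaced by $-\infty$.
\end{proof}

\subsection{Bounds on the threshold}

\begin{lemma}\label{lem:basic}
Fix $\epsilon>0$. W.o.p., the following hold for $1\le t\le5T$.
\begin{enumerate}[(a)]
\item At most $\epsilon N$ individuals of $\xi_t$ lie below $b_t-C_\epsilon$, where $C_\epsilon=0$ if $\beta=\infty$.
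\item For all $y\ge0$, $\nu_t(\{x:|x-b_t|\ge y\})\le CN\e^{b_t-y}$.
\item For $k\le n\le N$, the $n$ highest individuals of $\xi_{t-1}$ have at least $(1+c)n$ children whose position and score both exceed the position of their parent minus $C$.
\item $b_{t+1}\ge b_t-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Chebyshev's inequality, w.o.p.\ at most $\epsilon N$ children have noise larger than $C_\epsilon$, and the sum of $1+\e^{-2G}$ over all children is at most $CN$. The first fact gives (a). A rejected child at $x\ge b_t+y$ has $x\le b_t-G$, so its mass is at most $\e^{b_t-y}\e^{-2G}$. This gives (b). For large $C$, the number of children of one parent that are counted in (c) has mean larger than one. So (c) fails for a given $n$ with probability at most $\e^{-cn}$. Finally (a), with $\epsilon$ small, and (c) imply (d).
\end{proof}

We write $C_0$ for the constant $C_\epsilon$ with $\epsilon=1/2$.

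\begin{lemma}\label{lem:count}
There is $C$ with the following property. Let $w\ge C$, $0\le x\le w-C$, $r\ge w^2$ and $\varpi=w^{-C}\e^{-Cr/w^2}$. Start the branching random walk without selection from $n$ individuals at $x$. Except with probability $Cr\e^{w-x}/(n\varpi^2)$, there are at least $cn\e^x\varpi$ individuals in $[0,\infty)$ at time $r$ whose lineage has scores larger than $C_0$ at times $1,\dots,r$.
\end{lemma}

\begin{proof}
We first claim that, for a suitable constant $C'$,
\[
\P_x\big(S_j+G_j>C_0\text{ and }S_j\le w\text{ for }1\le j\le r,\ S_r\in[0,C']\big)\ge\varpi .
\]
With probability bounded below, a bounded number of upward steps brings the walk to a large constant distance from $0$ while respecting the constraints. (If $\beta<\infty$, we require $G_j>C_0$ during these steps.) By Donsker's theorem, each of the following moves then has probability bounded below:
\begin{itemize}
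\item passing, in time $\lfloor d^2/10\rfloor$, from a distance in $[d,2d]$ from the nearest end of $[0,w]$ to a distance in $[2d,4d]$ or in $[d/2,d]$, without coming closer than $d/4$ to either end;
\item staying in the middle half of $[0,w]$ for a time of order $w^2$, starting and ending in the middle third.
\end{itemize}
During a move at distance $d$, the constraint on the noises fails with probability at most $Cd^2\e^{-cd}$. Concatenating $O(\log w+r/w^2)$ moves proves the claim.

The mass of the lineages described in the claim thus has mean at least $n\e^x\varpi$. Decompose it into martingale increments, one for each generation. An individual at $y\le w$ contributes at most $C\e^{2y}\le C\e^{w+y}$ to the conditional variance, so the variance is at most $Cnr\e^{w+x}$. We conclude by Chebyshev's inequality.
\end{proof}

\begin{proposition}\label{prop:crude}
W.o.p.,
\begin{equation}\label{eq:lo}
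b_t\ge b_{t'}-C\log(t-t'+2)-C(t-t')/L^2,\qquad1\le t'\le t\le5T .
\end{equation}
If $M_0=N$, then w.o.p.\ $|b_t|+|\log(M_t/N)|\le Ck^2$ for $T\le t\le5T$.
\end{proposition}

\begin{proof}
In \eqref{eq:lo} we may assume that $b_{t'}$ is the largest threshold on $[t',t]$. Let $J=\lceil C_1(\log(t-t'+2)+(t-t')/L^2)\rceil$ with $C_1$ large, and let $r=t-t'-J$. If $r\le C$, use Lemma~\ref{lem:basic}(d). Otherwise apply Lemma~\ref{lem:count}, with $x=0$ and $w=\min(\sqrt r,L/2)$, to the displacements of the descendants of $\lceil N/2\rceil$ individuals lying above $b_{t'}-C_0$ at time $t'$. The failure probability is at most $N^{-1/3}$. All the lineages it provides have scores above $b_{t'}$, and so are kept. Hence at time $t-J$ there are $cN\varpi\ge k$ individuals above $b_{t'}-C_0$.

If we had $b_{t-J+i}<b_{t'}-C_0-Ci$ for all $1\le i\le J$, then Lemma~\ref{lem:basic}(c) would produce $(1+c)^JcN\varpi>N$ individuals at time $t$. So this inequality fails for some $i$, and Lemma~\ref{lem:basic}(d) gives $b_t\ge b_{t'}-CJ$.

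Now let $M_0=N$. By Doob's inequality, w.o.p.\ $M_t\le N\e^k$ for all $t$. Also $M_t\ge\frac N2\e^{b_t-C_0}$. In view of \eqref{eq:lo}, it remains to show that $\max_{t\le T}b_t\ge-C_2k^2$ for a large constant $C_2$. Suppose not.

The individuals in $[-1,L]$ carry at least half of the initial mass. So there are $y\in[-1,L]$ and $n\ge1$ individuals at or above $y$ with $n\e^y\ge cN/L$. W.o.p., the children of the $k$ highest individuals of each generation up to $T$ have displacements and noises larger than $-k$. W.o.p., the highest individual has at least two children in $k$ of the first $Ck$ generations. Thus, if $n<k$, there are $k$ individuals above $y-Ck^2$ after $Ck$ generations. Using Lemma~\ref{lem:basic}(c) as well, we find in all cases $\e^kn$ individuals above $y-C_3k^2$ at a deterministic time $O(k)$. Here $C_3$ does not depend on $C_2$.

Apply Lemma~\ref{lem:count} to their displacements, with $x=y+(C_2-C_3)k^2$, $w=x+C$ and $r=\lceil w^2\rceil$. Then $\varpi\ge L^{-C}$, and the failure probability is at most $L^C\e^{-k}$. The lineages obtained have scores above $-C_2k^2$, and so are kept. Their number is at least $cn\e^{k+x}L^{-C}>N$, a contradiction.
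\end{proof}

\section{Relaxation to a common profile}\label{sec:relax}

From now on the initial configuration is arbitrary and is translated so that $M_0=N$. All times lie in $[T,5T]$. Types are assigned no later than time $3T$, using only the past and independent randomness. A superscript $j$ restricts a quantity to type $j$. We write $\varepsilon_N$ for any term $O(N\e^{-cK})$, and we set
\[
\varphi(x)=\sin(\pi x/L)\1_{[0,L]}(x),\quad Z_t=\mu_t(\varphi),\quad m_t=\mu_t((-\infty,L/2]),\quad\cI=[-D-K,-D+K].
\]

The following consequences of Section~\ref{sec:apriori} hold w.o.p. First, \eqref{eq:kmt} and \eqref{eq:ballot} apply, and $\nu_t([-K,K]^c)=\varepsilon_N$. Moreover $m_t\ge N\e^{-Ck^2}$, since $N/2$ individuals lie above $b_t-C_0$ and only $o(N)$ lie above $K$.

Second, for $1\le r\le s$ and all intervals $I\subset(-\infty,2L/3]$,
\begin{equation}\label{eq:short}
\begin{split}
\mu_{t+r}(I)&=\int\mu_t(\d x)\,\P_x(\zeta>r,\ S_r\in I)+\varepsilon_N,\\
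\nu_{t+r}(I)&=\int\mu_t(\d x)\,\P_x(\zeta=r,\ S_r\in I)+\varepsilon_N,
\end{split}
\end{equation}
and likewise for each type. To see this, apply Lemma~\ref{lem:lln} with $U=L-K$ and Markov's inequality. The walk oscillates by $L/8$ within $s$ steps with probability at most $\e^{-cD^2}$. So, by the many-to-one formula, the lineages that exceed $U$ and end in $I$ have mass $\varepsilon_N$. For the same reason, starting points at distance $L/8$ or more from $I$ can be discarded in \eqref{eq:short}.

Third,
\begin{equation}\label{eq:tails}
\int_{-\infty}^{-D-K}F^\alpha_t(a)\d a+\int_{-D+K}^\infty\big(1-F(\xi'^\alpha_t,a)\big)\d a\le\e^{-cK}.
\end{equation}
For the first integral, use $F^\alpha_t(a)\le(1-q(-K/2-a))^{N/2}$, the bound $q(D+K/2)\ge c\e^{K/2}/N$, and the tail bound in Lemma~\ref{lem:q}(a). For the second, use $q(x)\le CL\e^{x-\Lambda}$ and the fact that $\xi'_t$ has mass at most $N\e^{Ck^2}$.

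\subsection{The mass does not accumulate near the threshold}

\begin{lemma}\label{lem:ui}
W.o.p., for $2T\le t\le t'\le t+s$ and $K\le y\le L/4$,
\begin{gather}
\mu_{t+s}((-\infty,y])\le Cy^2m_t/s+\varepsilon_N,\label{eq:low}\\
m_t\le C\mu_{t'}([cL/D,2L/3])\le CDZ_{t'},\label{eq:bulk}\\
\sum_{t<i\le t+s}\Delta^\alpha_i\le CD^2/L.\label{eq:ui}
\end{gather}
The last bound also holds in expectation.
\end{lemma}

\begin{proof}
The bound \eqref{eq:low} holds for all $t\ge T$, by \eqref{eq:short} and \eqref{eq:ballot}. Let $m'_t=\mu_t((\epsilon\sqrt s,L/2])$, where $\epsilon$ is a small constant. From any point of $(\epsilon\sqrt s,L/2]$, with probability at least $c\epsilon$, the Brownian motion stays above $K$ until time $s$ and ends in $(\epsilon\sqrt s+K,L/2-K]$. Hence
\[
m_{t+s}\le m'_{t+s}+C\epsilon^2m_t+\varepsilon_N,\qquad m'_{t+s}\ge c\epsilon\,m'_t-\varepsilon_N,
\]
with $c$ and $C$ independent of $\epsilon$. Choose $\epsilon$ so that $2C\epsilon^2\le\min(c\epsilon,1)$. Then
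\[
(m_{t+s}-2m'_{t+s})_+\le\tfrac12(m_t-2m'_t)_++\varepsilon_N .
\]
For $t\ge2T$ we can iterate $D^2$ times, which gives $m_t\le2m'_t+\varepsilon_N$ and hence $m_t\le3m'_t$. With probability bounded below, $B$ stays within $\epsilon\sqrt s/4$ of its starting point until time $s$. Together with \eqref{eq:short}, this gives \eqref{eq:bulk}.

For $a\in\cI$ and $t<i\le t+s$, Lemma~\ref{lem:q}(a) and \eqref{eq:bulk} give
\[
F^\alpha_i(a)\le\exp\big(-c\,\e^{-a-\Lambda}m_tL/D\big).
\]
The other factor in \eqref{eq:loss} is at most
\begin{equation}\label{eq:Q}
Q_i(a):=\sum_{x\in\xi'^\alpha_i\setminus\xi^\alpha_i}q(x-a)\le CD\,\e^{-a-\Lambda}\big(\nu_i(\R)+\varepsilon_N\big).
\end{equation}
By \eqref{eq:short}, the total mass rejected during $(t,t+s]$ is at most $m_t+\varepsilon_N$. Integrating over $\cI$ and using \eqref{eq:tails} proves \eqref{eq:ui}. The bound in expectation follows from the second moment bound in Lemma~\ref{lem:mart}.
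\end{proof}

In particular, $Z_t=N\e^{O(k^2)}$ w.o.p.\ for $t\ge2T$.

\subsection{The mass does not accumulate near the tip}

Put $z(a)=\frac{AL}\pi\e^{-a-\Lambda}$.

\begin{lemma}\label{lem:gumbel}
For $|a+D|\le2K$,
\begin{equation}\label{eq:sumq}
\sum_{x\in\xi^\alpha_t}q(x-a)=z(a)\Big(\sum_j\lambda_jZ^j_t+O(DM_t/L)\Big),
\end{equation}
and the same holds for any subpopulation. If $M_t\le L^{1-c_0}Z_t$ for some constant $c_0>0$, then with $w=z(a)\sum_j\lambda_jZ^j_t$,
\begin{equation}\label{eq:gumbel}
|F^\alpha_t(a)-\e^{-w}|\le CL^{-c}\,w\,\e^{-w/2}.
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:q}(b) gives $g(x+\alpha_j-a)=\frac{AL}\pi\varphi(x)+O(D)$, which is \eqref{eq:sumq}. Under the additional assumption, the terms $q_i$ of this sum add up to $w(1+O(DL^{-c_0}))$. Each of them is at most $C(\e^{-a-\Lambda}M_t)^{2/3}\le C(wL^{-c_0})^{2/3}$. We conclude with the inequality $0\le\e^{-\sum q_i}-\prod(1-q_i)\le2\e^{-\sum q_i}\sum q_i^2$.
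\end{proof}

\begin{lemma}\label{lem:spread}
W.h.p., $M_{3T}\le L^{1/4}Z_{3T}$.
\end{lemma}

\begin{proof}
Let $t_2=3T$, $t_1=t_2-\lceil L^2\rceil$ and $h=\frac1{10}\log L$. We work on the $\cF_{t_1}$-measurable event on which \eqref{eq:tails} and \eqref{eq:bulk} hold with $t=t'=t_1$. Let $a_1$ be the integer such that $F_{t_1}(a_1-1)<\frac12\le F_{t_1}(a_1)$, and let $u=a_1+\Lambda$. Then $|a_1+D|\le K+2$, no individual lies above $u+C$, and $\sum_{x\in\xi_{t_1}}q(x-a_1)\le\log2$.

Set $\rho(x)=1+\min(L,|u-x|)$. By Lemma~\ref{lem:q}(a), $\e^{x-u}\rho(x)\le CDq(x-a_1)$ for $cL/D\le x\le u+C$. By \eqref{eq:bulk}, the region below $cL/D$ changes $\mu_{t_1}(\rho)$ by at most a constant factor. Therefore
\[
M_{t_1}\le\mu_{t_1}(\rho)\le CD\e^u .
\]
By Doob's inequality, w.h.p.\ no individual exceeds $u+h$ after time $t_1$. The Brownian coupling shows that the walk started at $x$ stays below $u+h$ for $\lceil L^2\rceil$ steps with probability at most $CK\rho(x)/L$. By the many-to-one formula and Markov's inequality, w.h.p.
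\begin{equation}\label{eq:Mup}
M_{t_2}\le\e^uL^{-9/10}.
\end{equation}

Next we check that $F_{t_1}(a_1-h+1)\le L^{-c}$. If some individual lies above $u-h/2$, this follows from the tail bound in Lemma~\ref{lem:q}(a). Otherwise, the two-sided bound there gives $\sum q(x-a_1+h/2)\ge ch^{-1}\e^{h/2}\sum q(x-a_1+1)$, and the last sum is at least $1/2$.

Put $a_2=a_1-h+v(t_2-t_1)=a_1-h+O(1)$. Selection at time $t$ increases the integral of $F$ over any interval by at most $\Delta_t$. So the monotonicity of $F$ in $a$, \eqref{eq:martF} and \eqref{eq:ui} give, on our event,
\[
\E F_{t_2}(a_2)\le\E\int_0^1F_{t_2}(a_2+y)\d y\le L^{-c}+\E\sum_{t_1<t\le t_2}\Delta_t\le L^{-c}+CD^4/L .
\]
Thus w.h.p.\ $F_{t_2}(a_2)\le1/2$, and then \eqref{eq:sumq} gives $1\le C\e^{h-u}(LZ_{t_2}+DM_{t_2})$. With \eqref{eq:Mup} we obtain $Z_{t_2}\ge c\e^uL^{-11/10}$, and the lemma follows.
\end{proof}

Define $p_j=Z^j_{3T}/Z_{3T}$, with an arbitrary convention if $Z_{3T}=0$. An individual contributes at most $N\e^{-K}+CKM_{3T}/L$ to $Z_{3T}$, as one sees by distinguishing whether it lies below $L-K$ or not. Hence, w.h.p.,
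\begin{equation}\label{eq:atoms}
\max_{x\in\xi_{3T}}\e^x\varphi(x)\le L^{-1/2}Z_{3T}.
\end{equation}

\subsection{The profile of each type}

\begin{proposition}\label{prop:profile}
W.h.p., for all $t\in[4T,5T]$, $j\in\cJ$ and all intervals $I\subset(-\infty,L/2]$,
\begin{gather*}
M_t\le L^{1-c}Z_t,\qquad Z^j_t=\e^{v(t-3T)}Z_{3T}\big(p_j+O(L^{-c})\big),\\
\mu^j_t(I)=Z_t\Big(\frac{2p_j}L\int_I\varphi+O(L^{-c})\Big).
\end{gather*}
\end{proposition}

\begin{proof}
We work on the $\cF_{3T}$-measurable event on which $M_{3T}\le L^{1/4}Z_{3T}$ and $Z_{3T}=N\e^{O(k^2)}$. Let $r=t-3T\in[T,2T]$ and $\bar Z_t=\e^{vr}Z_{3T}$. Write $\mu_t=\tilde\mu_t+\hat\mu_t$, where $\tilde\mu_t$ is due to the lineages that stay below $U=L-K$ from time $3T$ on. Tildes and hats have the same meaning for the other quantities.

By the coupling, the walk killed at $\zeta$ and above $U$ is sandwiched between Brownian motions killed outside $[K,L-2K]$ and outside $[-K,L]$. In their eigenfunction expansions, the higher modes are smaller than $\e^{vr}$ by a factor $\e^{-ck}$. The principal eigenvalues equal $|v|+O(D/L^3)$, and $\e^{vr}\ge\e^{-Ck}$. So, uniformly in $x$ and in the interval $I$,
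\[
\P_x\big(\zeta>r,\ \max_{i\le r}S_i\le U,\ S_r\in I\big)=\e^{vr}\Big(\frac2L\varphi(x)\int_I\varphi+O(D^2/L)\Big).
\]
By Lemma~\ref{lem:lln}, w.o.p., for all $t$ and all intervals $I\subset\R$,
\begin{equation}\label{eq:tilde}
\tilde\mu^j_t(I)=\bar Z_t\Big(\frac{2p_j}L\int_I\varphi+O(L^{-2/3})\Big).
\end{equation}
In particular $\tilde Z^j_t=\bar Z_t(p_j+O(L^{-2/3}))$ and $\tilde M_t\le C\bar Z_t$.

We now show that $\hat\mu_t$ is small. Choose $a$ with $z(a)Z_{3T}=1$, and put $a_t=a+vr$. Then $a_t=-D+O(k^2)$ and $z(a_t)\bar Z_t=1$. By Lemma~\ref{lem:gumbel} and \eqref{eq:tilde}, there is $\epsilon=L^{-c}$ such that $F_{3T}(a)\ge\e^{-1}-\epsilon$ and, w.o.p., $\tilde F_t(a_t)\le\e^{-1}+\epsilon$ for all $t\in[4T,5T]$. Selection only increases $F$. So by \eqref{eq:martF}, the process $F_t(a_t)=\tilde F_t(a_t)\hat F_t(a_t)$ is a submartingale up to a total error $O(L^4\e^{-D})$. Stop it at the first $t\in[4T,5T]$ for which $\hat F_t(a_t)\le1-\sqrt\epsilon$, or at $5T$ if there is none. Optional stopping shows that such a time exists with probability $O(\sqrt\epsilon)$. Thus, w.h.p.,
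\[
\sum_{x\in\hat\xi_t}q(x-a_t)\le L^{-c_1}\quad\text{for all }t\in[4T,5T],
\]
for some constant $c_1\in(0,1)$.

As $q(\Lambda)\ge c$, no individual of $\hat\xi_t$ lies above $a_t+\Lambda$. Those below $a_t$ have mass $\varepsilon_N$. Lemma~\ref{lem:q}(a) therefore gives
\[
\hat M_t\le CL^{1-c_1}\bar Z_t,\qquad\hat Z_t\le CKL^{-c_1}\bar Z_t,\qquad\hat\mu_t([y,L/2])\le CL^{1-c_1}\bar Z_t/y .
\]
Take $y=L^{1-c_1/2}$. By \eqref{eq:low} and \eqref{eq:bulk}, $\mu_t((-\infty,y])\le CD^3L^{-c_1}Z_t$. Combining these bounds with \eqref{eq:tilde} proves the proposition.
\end{proof}

\section{The effect of selection and proofs of the theorems}\label{sec:proofs}

\subsection{The rejected children}

Let $t_0=5T-s$, $W=(t_0,5T]$ and $Z=Z_{t_0}$. Let $\nu$ be the restriction of $\sum_{t\in W}\nu_t$ to $[-K,K]$. We denote its total mass by $|\nu|$ and its mean position by $\bar x$. Let $\mathbf f_t$ be the vector of the proportions of the types among the $N$ individuals of generation $t$. In the next two lemmas we argue on the w.h.p.\ event on which all the preceding estimates hold. On this event $Z_t=Z(1+O(D^{-2}))$ for $|t-t_0|\le s$.

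\begin{lemma}\label{lem:flux}
W.h.p., $|\nu|=\pi\sigma^2sZL^{-2}(1+O(D^{-2}))$. Moreover $\bar x$ and all the thresholds $b_t$, $t\in W$, are equal to $\log(Z/(NL^2))+O(\log D)$.
\end{lemma}

\begin{proof}
By \eqref{eq:kmt} and the reflection principle, $\P_x(\zeta\le s)=2\P_0(B_s>x)+O(K/\sqrt s)$ for $x\ge0$. So \eqref{eq:short} and Proposition~\ref{prop:profile} give
\[
|\nu|=\frac{2Z}L\int_0^{L/2}\varphi(x)\,2\P_0(B_s>x)\d x+O(L^{-c}Z)=\frac{2\pi Z}{L^2}\cdot\frac{\sigma^2s}2\,\big(1+O(D^{-2})\big).
\]
Let $t\in W$. At least $N/3$ individuals lie in $[b_t-C_0,K]$, so \eqref{eq:low} gives $N\e^{b_t}\le CK^2Z/s\le D^3Z/L^2$.

Conversely, $\mu_{t-s}([\sqrt s,2\sqrt s])\ge cZ/D^2$. From any point of this interval, with probability at least $cK^2/s$, the Brownian motion stays above $K$ until time $s-K^2$, is then in $[K,2K]$, and reaches $-K$ before time $s$. By \eqref{eq:kmt} and \eqref{eq:short}, the mass rejected during $(t-K^2,t]$ is at least $cK^2Z/L^2$. By Lemma~\ref{lem:basic}(b), $N\e^{b_{t'}}\ge cZ/L^2$ for some $t'$ in this period. Then \eqref{eq:lo} gives $b_t\ge b_{t'}-C\log K$.

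Finally, apply Lemma~\ref{lem:basic}(b) with $y=C\log D$ and $C$ large. It shows that all but a fraction $1/K$ of $\nu$ lies within $O(\log D)$ of $\log(Z/(NL^2))$. This gives the estimate for $\bar x$.
\end{proof}

\begin{lemma}\label{lem:mix}
W.h.p., for every $j\in\cJ$,
\[
|\nu^j|=|\nu|\big(p_j+O(L^{-c})\big),\qquad\int x\,\nu^j(\d x)=|\nu|\big(p_j\bar x+O(L^{-c})\big).
\]
Moreover $\mathbf f_{5T}-p\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\phi$ be supported in $[-K,K]$, with total variation at most $C\|\phi\|_\infty$. For the walk started in generation $t_0$, consider one of the two choices
\begin{align*}
\Psi(x)&=\E_x[\phi(S_\zeta);\,\zeta\le s],&\Theta&=\|\phi\|_\infty;\\
\Psi(x)&=\E_x[\phi(S_s);\,\zeta>s],&\Theta&=CK^2\|\phi\|_\infty/s .
\end{align*}
In both cases $|\Psi|\le\Theta$, by \eqref{eq:ballot} in the second case. The same bound holds for the corresponding function of a walk started at any time up to $t_0+s/2$.

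Let $c_0$ be the exponent in Proposition~\ref{prop:profile} and $\delta=c_0/3$. From $x\ge L^{1-\delta}$, the walk is killed during its first $\lfloor L^{2-2\delta}/K\rfloor$ steps with probability at most $\e^{-cK}$. By the Markov property at that time and \eqref{eq:tv}, $\Psi$ oscillates by at most $C\Theta\sqrt KL^{-\delta}$ on any interval of length $L^{1-2\delta}$ in $[L^{1-\delta},L/2]$. Cover this range by $O(L^{2\delta})$ such intervals. Proposition~\ref{prop:profile} shows that the signed measure $\mu^j_{t_0}-p_j\mu_{t_0}$ gives mass $O(ZL^{-3\delta})$ to each of them. It also shows that the mass below $L^{1-\delta}$ is $O(ZL^{-2\delta})$. Hence
\[
\Big|\int_{(-\infty,L/2]}\Psi\,\d(\mu^j_{t_0}-p_j\mu_{t_0})\Big|\le\Theta ZL^{-c}.
\]
This bound is deterministic, and it holds for all thresholds in $[-K/4,K/4]$. By \eqref{eq:short}, the first choice of $\Psi$ with $\phi(x)=\1_{[-K,K]}(x)$ and $\phi(x)=x\1_{[-K,K]}(x)$ gives the claims on $\nu^j$.

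For the last claim, fix $\epsilon>0$ and take the second choice, with $\phi(x)=\e^{-x}\1_{[b_{5T}-C_\epsilon,K]}(x)$. Then $\mu^j_{5T}(\phi)$ is the number of individuals of type $j$ in this interval. W.o.p., the interval contains all but $\epsilon N+o(N)$ individuals. By Lemma~\ref{lem:flux}, $\Theta Z\le ND^C$, so $\mu^j_{5T}(\phi)-p_j\mu_{5T}(\phi)=o(N)$. As $\epsilon$ is arbitrary, the claim follows.
\end{proof}

For a probability vector $p$ on $\cJ$, let
\[
h_\lambda(p)=\frac{\sum_j\lambda_jp_j\log\lambda_j}{\lambda\cdot p}-\log(\lambda\cdot p).
\]

\begin{proposition}\label{prop:drift}
Uniformly in the initial configuration and in the assignment of types,
\begin{gather}
\E[H^\alpha_{5T}-H_{5T}]=\E\log(\lambda\cdot\mathbf f_{5T})+o(1),\label{eq:level}\\
\E\sum_{t\in W}(\Delta^\alpha_t-\Delta_t)=\frac s{\tau_N}\big(\E h_\lambda(\mathbf f_{5T})+o(1)\big),\label{eq:driftdiff}\\
\E\sum_{t\in W}\Delta_t=\frac s{\tau_N}\big(D-3\log L+O(\log D)\big).\label{eq:drift0}
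\end{gather}
\end{proposition}

\begin{proof}
We first argue on the w.h.p.\ event. Let $w=w(a)=z(a)Z\,\lambda\cdot p$, so that $|\d w|=w\,|\d a|$. By Proposition~\ref{prop:profile} and \eqref{eq:gumbel},
\begin{equation}\label{eq:Fw}
F^\alpha_t(a)=\e^{-w}+O(D^{-2}w\e^{-w/3}),\qquad t\in W,\ a\in\cI .
\end{equation}
As $a$ runs through $\cI$, $w$ covers $[\e^{-K/2},\e^{K/2}]$. With \eqref{eq:tails}, this gives
\[
H^\alpha_{5T}-H_{5T}=\int_\R(F_{5T}-F^\alpha_{5T})\,\d a=\log(\lambda\cdot p)+o(1).
\]
The left-hand side is always bounded by $1$, so \eqref{eq:level} follows from Lemma~\ref{lem:mix}.

By \eqref{eq:Q} and Lemma~\ref{lem:flux}, $\sum_{t\in W}Q_t(a)\le CwDs/L^3$ for $a\in\cI$. The second factor in \eqref{eq:loss} is $Q_t(a)+O(Q_t(a)^2)$. Therefore \eqref{eq:tails} and \eqref{eq:Fw} yield
\[
\sum_{t\in W}\Delta^\alpha_t=\int_\cI\e^{-w}\sum_{t\in W}Q_t(a)\,\d a+o(s/L^3).
\]
If $|x|\le K$ and $a\in\cI$, then $|x+\alpha_j-a-D|\le3K$. So Lemma~\ref{lem:q}(c) and Lemma~\ref{lem:mix} give
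\[
\sum_{t\in W}Q_t(a)=\frac{\pi|\nu|}{LZ}\,w\sum_j\frac{\lambda_jp_j}{\lambda\cdot p}\big(\bar x+\alpha_j-a+d_N+o(1)\big).
\]
Here $-a=\log w+\Lambda-\log(ALZ/\pi)-\log(\lambda\cdot p)$. Integrating over $\cI$, we obtain
\[
\sum_{t\in W}\Delta^\alpha_t=\frac{\pi|\nu|}{LZ}\big(h_\lambda(p)+\Gamma+o(1)\big),
\]
where
\[
\Gamma=\bar x+d_N+\Lambda-\log\frac{ALZ}\pi+\int_0^\infty\e^{-w}\log w\,\d w
\]
does not depend on $\alpha$. Lemma~\ref{lem:flux} gives $\Gamma=D-3\log L+O(\log D)$ and $\pi|\nu|/(LZ)=(s/\tau_N)(1+O(D^{-2}))$.

It remains to take expectations. By \eqref{eq:ui} and Lemma~\ref{lem:mart}, the complement of the w.h.p.\ event contributes $O(L^{-c}D^2/L)=o(s/\tau_N)$. By Lemma~\ref{lem:mix} we may replace $p$ by $\mathbf f_{5T}$.
\end{proof}

\subsection{Speed and genealogy}

The quantities in Proposition~\ref{prop:drift} are invariant under translations. By the Markov property, the proposition applies to every time interval $[t-5T,t]$.

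\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Fix $N$ large. By Lemma~\ref{lem:mart} and the strong law for martingales with bounded variances, almost surely
\[
\limsup_{t\to\infty}\Big|\frac{H_t}t-v+\frac1t\sum_{i\le t}\Delta_i\Big|\le CL^2\e^{-D}.
\]
Let $V_i$ be the sum of the losses during $((i-1)s,is]$. For $is\ge5T$, the conditional mean $\E[V_i\mid\cF_{is-5T}]$ is given by the right-hand side of \eqref{eq:drift0}. Along arithmetic progressions of step $\lceil5T/s\rceil$, the variables $V_i-\E[V_i\mid\cF_{is-5T}]$ are martingale differences with bounded variances. Using \eqref{eq:v}, we see that almost surely every limit point of $H_t/t$ equals
\[
v-\frac{\pi^2\sigma^2}{L^3}\big(D-3\log L+O(\log D)\big)=-\frac{\pi^2\sigma^2}{2L^2}+\frac{\pi^2\sigma^2}{L^3}\big(3\log L+O(\log D)\big).
\]
Since $\log D=O(\log\log L)$, the theorem follows from \eqref{eq:Hmax} after undoing the normalization.
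\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coal}]
For a smooth function $\psi$ on the simplex of probability vectors on $\cJ$, with vertices $(e_j)$, let
\[
\cA\psi(p)=\int_0^1\sum_jp_j\big[\psi((1-x)p+xe_j)-\psi(p)\big]\frac{\d x}{x^2}.
\]
This operator preserves the polynomials of degree at most $n$. It is dual to the Bolthausen-Sznitman coalescent in the following sense \cite{BLG03}. Run the coalescent on $\{1,\dots,n\}$ for time $u$, and give its blocks independent types with law $p$. The probability that each $i$ receives type $j_i$ is then $\e^{u\cA}\psi(p)$, where $\psi(p)=p_{j_1}\cdots p_{j_n}$.

Let $\psi_\lambda(p)=\log(\lambda\cdot p)$. Since
\[
\int_0^1\big(\log(1+xy)-xy\big)\frac{\d x}{x^2}=y-(1+y)\log(1+y),
\]
taking $y=\lambda_j/(\lambda\cdot p)-1$ and averaging over $j$ gives $\cA\psi_\lambda=-h_\lambda$.

\emph{Step 1: the proportions.} Assign types in a generation $r\ge3T$, and let $r+2T\le t'\le t\le t'+C\tau_N$. Sum \eqref{eq:martH} over $(t',t]$, for $\alpha$ and for $0$, and subtract. Apply \eqref{eq:level} at $t'$ and $t$, and average \eqref{eq:driftdiff} over the windows $(i-s,i]$ with $t'<i\le t$. The boundary terms are $O(D^2/L)$ by \eqref{eq:ui}. We obtain, for $\psi=\psi_\lambda$,
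\begin{equation}\label{eq:ode}
\E\psi(\mathbf f_t)-\E\psi(\mathbf f_{t'})-\frac1{\tau_N}\sum_{t'<i\le t}\E\,\cA\psi(\mathbf f_i)\longrightarrow0,
\end{equation}
uniformly in $t'$ and $t$. Take $\lambda_j=1+uy_j$ with $y\in[-1,1]^\cJ$. The left-hand side of \eqref{eq:ode} is holomorphic and uniformly bounded in $|u|<1/2$, and it tends to zero for real $u$. By Vitali's theorem, its Taylor coefficients tend to zero. So \eqref{eq:ode} holds for $\psi(p)=(y\cdot p)^n$. These functions span the polynomials of degree at most $n$ on the simplex. Gronwall's lemma in this finite-dimensional space shows that, for every polynomial $\psi$,
\begin{equation}\label{eq:semigroup}
\E\psi(\mathbf f_t)=\E\big[(\e^{(t-t')\cA/\tau_N}\psi)(\mathbf f_{t'})\big]+o(1).
\end{equation}

\emph{Step 2: the partitions.} Fix $0<u_1<\dots<u_m$ and an integer $R$, and let $r_i=t_N-\lfloor u_i\tau_N\rfloor$. Give the individuals of each generation $r_i$ independent uniform colors in $\{1,\dots,R\}$. The type of an individual is the list of the colors of its ancestors in those generations $r_i$ that have already occurred.

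Consider the time interval $[r_i-3T,r_i+2T]$. By \eqref{eq:atoms} and Chebyshev's inequality, the vector $p$ associated with it is asymptotically the product of its marginal on the older types and the uniform law on the new color. By Lemma~\ref{lem:mix}, the same is true of $\mathbf f_{r_i+2T}$.

We now alternate this fact with \eqref{eq:semigroup} and the duality, from the oldest generation $r_m$ to $t_N$. By induction, for every $n$, the types of $n$ individuals sampled from generation $t_N$ converge in law to the following types. Run a Bolthausen-Sznitman coalescent on $\{1,\dots,n\}$, color its blocks independently and uniformly at each time $u_i$, and record the $m$ colors received by each integer. Sampling with or without replacement changes probabilities by at most $n^2/N$.

In both the particle system and the coalescent, the $m$ partitions defined by equality of colors coincide with the $m$ ancestral partitions, except with probability at most $mn^2/R$. Letting $N\to\infty$ and then $R\to\infty$ completes the proof.
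\end{proof}

\end{document}
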